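\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\ii}{\mathrm i}
\newcommand{\step}[2]{\par\medskip\noindent Step #1. \emph{#2}}

\begin{document}

\title{Stability and nullity of the Kelvin foam}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kelvin's foam is stable under variations that preserve the volume of every cell. The second variation is reduced to a discrete form in the averages of the variation over the triple junctions. Fourier analysis on the lattice splits this form into finite-dimensional pieces, which we estimate uniformly in the frequency. For every period lattice, the volume-constrained Morse index is zero and the nullity is three. The second variation is also positive for compactly supported variations and for shears of the period lattice.
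\end{abstract}

\maketitle

\section{Introduction}
In 1887 Kelvin \cite{Kelvin} described a partition of $\R^3$ into congruent cells that obeys Plateau's laws. Each cell has six planar quadrilateral faces and eight non-planar minimal hexagonal faces. Weaire and Phelan \cite{WP} later found an equal-volume foam with less area. See Kusner--Sullivan \cite{KS} for a mathematical comparison of the two. Thus the Kelvin foam is not a global minimizer. In this paper we settle the question of whether it is stable.

Kelvin regarded his foam as a stable equilibrium on physical grounds, and its shear moduli have been computed numerically \cite{KR}. We know of no earlier proof of stability. The closest theorems known to us are due to Milman and Xu \cite{MX}, who prove stability for a large class of partitions with flat or spherical interfaces, and to Ross \cite{Ross}, who treats the smooth Schwarz $P$ and $D$ surfaces for one fixed period lattice. The Kelvin foam has non-umbilic faces, curved triple junctions and tetrahedral points. Moreover, there is no spectral gap that is uniform in the period, because slowly varying translations cost arbitrarily little.

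Let $K$ be the Kelvin foam (Definition \ref{def:foam}), let $\Lambda$ be its body-centered cubic translation lattice, and let $Q$ be the second variation of area. A variation is \emph{volume-preserving} if it preserves the volume of each cell to first order.

\begin{thm}\label{thm:main}
Let $\Lambda'\subset\Lambda$ be any sublattice of finite index.
\begin{enumerate}
\item[(a)] On volume-preserving normal variations of $K/\Lambda'$, the form $Q$ has Morse index zero and nullity three. It vanishes only on the normal components of translations.
\item[(b)] $Q$ is positive on every nonzero, compactly supported, volume-preserving normal variation of $K$.
\item[(c)] Let $\Psi_t$ be a smooth family of diffeomorphisms of $\R^3$ that preserve the volume of each cell. Assume that $\Psi_0=\mathrm{id}$ and $\Psi_t(x+\lambda)=\Psi_t(x)+L_t\lambda$ for $\lambda\in\Lambda'$, with $L_t$ linear. Then the area of a period of $\Psi_t(K)$ has nonnegative second derivative at $t=0$. This derivative is positive unless the initial normal velocity is that of a rigid motion.
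\end{enumerate}
\end{thm}

These are statements about the second variation. We make no claim about minimality under finite perturbations.

The method is adapted from Matinpour's computation of the index of rotational $Y$-surfaces \cite{Mat}, which builds on Wang's second-variation formula \cite{Wang} and Tran's Dirichlet-to-Neumann decomposition \cite{Tran}. There the faces are eliminated in favor of junction data, and symmetry leaves a finite-dimensional junction form in each Fourier mode. Here translations replace rotations, and the junction data are a priori infinite-dimensional in each mode. The new point is to retain only one number per face and edge, the average with respect to the curvature of the edge. This relaxation loses nothing on translations, so it remains effective at long wavelengths. The numerical input consists of five values of the beta function and a few evaluations of elementary functions.

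Section \ref{sec:background} constructs the foam. Section \ref{sec:framework} estimates the faces and carries out the Fourier decomposition. Section \ref{sec:index} proves Theorem \ref{thm:main}.

\section{Background and Notation}\label{sec:background}

\subsection{The Gauss Triangle}
Three constants occur throughout:
\[
\delta=\arcsin\tfrac13=0.33983\ldots,\quad
\alpha=\frac{\arccos\frac13}{2\pi}=0.19591\ldots,\quad
\beta=\frac{\sqrt2-1}{2\delta}=0.6094\ldots.
\]
We also put $\varepsilon=\beta-\frac12>0$. The letter $\nu$ always denotes an outward unit conormal.

Let $T=\{N\in S^2:N_1,N_2,N_3\ge\frac12\}$. This is a convex circular triangle with center $o=(1,1,1)/\sqrt3$ and angles $2\pi\alpha$. The side on which $N_i=\frac12$ has \emph{type $i$}. The side of type one is
\[
N=\tfrac12e_1+\tfrac{\sqrt3}2\mu(\varphi),\qquad
\mu(\varphi)=\bigl(0,\cos(\tfrac\pi4-\varphi),\sin(\tfrac\pi4-\varphi)\bigr),\qquad |\varphi|\le\tfrac\delta2.
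\]
We use the corresponding parameter $\varphi$ on the other sides. The $\varphi$-average of $N_j$ over the side of type $i\ne j$ is $\beta$.

Let $r$ be the spherical distance to $o$. On $\partial T$ we have $\cos r=\frac1{2\sqrt3}+\frac1{\sqrt2}\cos\varphi$, so $r\le\delta/2$ on $T$. The flux of $\sin r\,\partial_r$ through $\partial T$ is $\varpi\,d\varphi$, where
\begin{equation}\label{eq:varpi}
\varpi=\frac1{\sqrt3}-\frac{\cos r}2=\frac{\sqrt3}4-\frac{\cos\varphi}{2\sqrt2}\in[0.0794,\,0.0846].
\end{equation}

\subsection{The Kelvin Foam}
The following surface is Kelvin's hexagon \cite{Kelvin,KS}. We include its construction because the estimates below use the Weierstrass data. Put $O=(1,1,1)$.

\begin{prop}\label{prop:hexagon}
There is an embedded minimal hexagon $H\subset[0,2]^3$ with the following properties.
\begin{enumerate}
\item[(a)] Its vertices are the permutations of $(0,1,2)$. It contains its three long diagonals and is invariant under coordinate permutations and under $x\mapsto2O-x$.
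\item[(b)] Its Gauss map $N$ is a double cover of $T$, branched at $O$, with deck transformation $x\mapsto2O-x$.
\item[(c)] It has one edge in each face of the cube. The edge in $\{x_1=2\}$ is a strictly convex arc from $(2,0,1)$ to $(2,1,0)$ with outer normal $\mu(\varphi)$. Along this edge, $\nu=\frac{\sqrt3}2e_1-\frac12\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
\step1{One sixth of the hexagon.}
Let $N$ map the upper half-plane conformally onto $U=T\cap\{N_1\le N_2,\ N_1\le N_3\}$, sending $\infty$ to $o$ and $\pm1$ to the vertices $\varphi=\pm\delta/2$. The angles of $U$ at these points are $2\pi/3,\pi\alpha,\pi\alpha$. For real $c\ne0$, the Weierstrass representation gives a conformal minimal immersion $x(\xi)$ with unit normal $N$ and
\begin{equation}\label{eq:hopf}
dx\cdot dN=c\operatorname{Re}\Phi,\qquad |dx|\,|dN|=|c\,\Phi|,\qquad
\Phi=(1-\xi^2)^{-3/2}d\xi^2.
\end{equation}
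The speed $|dx|/|d\xi|$ has order $|\xi\mp1|^{-1/2-\alpha}$ at $\pm1$ and order $|\xi|^{-4/3}$ at infinity. Hence $x$ extends continuously to the three corners.

On $(-1,1)$ the differential $\Phi$ is real, so $dx$ is parallel to $dN$. The image is a strictly convex arc in a plane $x_1=\mathrm{const}$. On $(1,\infty)$ the differential is imaginary, so $dx$ is orthogonal to $N$ and $dN$. There $N_1=N_3$, and the image is a segment parallel to $e_1-e_3$. Choose $c$ and a translation so that $x(\infty)=O$ and $x(1)=(2,1,0)$. The symmetry $\xi\mapsto-\bar\xi$ gives $x(-1)=(2,0,1)$. Thus $dx$ is a positive multiple of $d\mu$ on the arc, and $\mu$ is its outer normal.

\step2{Reflection and embeddedness.}
Schwarz reflection in the segments produces six pieces, which close up to a hexagon $H$. It is regular at $O$, as one sees in the coordinate $\xi^{-1/3}$. This gives (a) and (b).

Each edge lies in the triangle bounded by its chord and its end tangents. Hence $\partial H$ lies on the boundary of the cube, and the maximum principle places the interior of $H$ in the open cube. This determines the sign of $\nu$ in (c). Projection along $o$ maps the six edges injectively into the six sectors cut out by the diagonals. It is a local diffeomorphism in the interior because $N\cdot o>0$. A degree count shows that $H$ is a graph.
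\end{proof}

\begin{defn}\label{def:foam}
Reflect $H$ repeatedly in the planes $x_i\in2\Z$. The edges close up in fours and bound convex planar quadrilaterals, all congruent to one quadrilateral $F$. The \textbf{Kelvin foam} $K$ is the union of these hexagons and quadrilaterals.
\end{defn}

Along the edge in Proposition \ref{prop:hexagon}(c), the three conormals are $\pm\frac{\sqrt3}2e_1-\frac12\mu$ and $\mu$. They sum to zero, so $K$ is stationary. The cells are centered at the points of
\[
\Lambda=4\Z^3\cup\bigl(4\Z^3+(2,2,2)\bigr).
\]
We label faces by their centers. The hexagons are the points $h\in(2\Z+1)^3$, and the quadrilaterals normal to $e_i$ are the points $y\in\Lambda+2e_i$. The edge shared by $h$ and $h+2e_i$ is labeled $h+e_i$ and has type $i$. If $\{i,k,l\}=\{1,2,3\}$, the edges of $y\in\Lambda+2e_i$ are $y\pm e_k\pm e_l$. Each hexagon is identified with $H$ by the reflections above.

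\subsection{The Geometry of an Edge}
Let $R=ds/d\varphi$ be the radius of curvature of an edge, and let $\langle\cdot\rangle$ denote the $\varphi$-average over it.

\begin{lem}\label{lem:geometry}
The following hold.
\begin{enumerate}
\item[(a)] $2\le|F|\le8-4\sqrt2$, $\ \int_HN_i\,dA=4-\frac12|F|$, and $|H|\le5.28$.
\item[(b)] On $\partial H$ we have $|x-O|^2\le2$ and $1.1547\le(x-O)\cdot\nu\le1.22$.
\item[(c)] $\langle R\rangle\langle R^{-1}\rangle\le2.1$ and $\langle R^2\rangle\le1.64\langle R\rangle^2$.
\end{enumerate}
\end{lem}

\begin{proof}
\step1{Consequences of convexity.}
The vertices of $F$ span a square of side $\sqrt2$. Each edge lies in the isosceles triangle over a side with base angles $\delta/2$. Since $\tan(\delta/2)=3-2\sqrt2$, the apex has distance $2\sqrt2-2$ from the center of $F$. This gives the bounds for $|F|$ and $|x-O|$. On the edge in $\{x_1=2\}$ it also gives
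\[
\cos(\tfrac\pi4-|\varphi|)\le x\cdot\mu\le(2\sqrt2-2)\cos\varphi.
\]
Part (b) now follows from $(x-O)\cdot\nu=\frac12(\sqrt3+\sqrt2\cos\varphi-x\cdot\mu)$. The divergence theorem on one side of $H$ in the cube gives $\int_HN_i\,dA+\frac14|F|=4-\frac14|F|$. Since $N\cdot o\ge\cos(\delta/2)$, we obtain $|H|\le3\sqrt3/\cos(\delta/2)<5.28$.

\step2{The Schwarz triangle map.}
Compose the map $N(\xi)$ with a M\"obius transformation to obtain a function $\tau$ equal to $\tan(\varphi/2)$ on $(-1,1)$. By Schwarz's theorem on circular triangles \cite[Chapter V]{Nehari}, $\tau$ is a quotient of two solutions of the Fuchsian equation with exponent differences $\alpha,\alpha,\frac23$ at $-1,1,\infty$. This equation is
\[
\bigl((1-\xi^2)^{1-\alpha}Y'\bigr)'=-c_0(1-\xi^2)^{-\alpha}Y,\qquad
c_0=\tfrac19-(\tfrac12-\alpha)^2=0.01864\ldots.
\]
Since $\tau$ is odd and finite, its denominator is the even solution $Y$ with $Y(0)=1$, and $Y>0$ on $(-1,1)$. Put
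\[
B(t)=\int_{-1}^1(1-\xi^2)^{t-1}d\xi=\frac{\sqrt\pi\,\Gamma(t)}{\Gamma(t+\frac12)}.
\]
To three decimal places,
\[
\begin{array}{c|ccccc}
t&\alpha&\frac12-\alpha&3\alpha-\frac12&1-3\alpha&1-\alpha\\ \hline
B(t)&6.375&4.508&12.728&3.600&2.292
\end{array}
\]
The equation shows that $Y$ decreases on $[0,1)$ and that
\[
-Y'\le\tfrac12c_0B(1-\alpha)\,\xi(1-\xi^2)^{\alpha-1}.
\]
Thus $1\ge Y\ge1-c_0B(1-\alpha)/(4\alpha)>0.945$. Also $\tau^2\le\tan^2(\delta/4)<0.0073$. Hence $P=Y^2(1+\tau^2)$ satisfies $\sup P\le1.13\inf P$. The Wronskian and \eqref{eq:hopf} give constants $c_1,c_2>0$ with
\[
d\varphi=c_1(1-\xi^2)^{\alpha-1}P^{-1}d\xi,\qquad
ds=c_2(1-\xi^2)^{-1/2-\alpha}P\,d\xi.
\]
Consequently,
\[
\langle R\rangle\langle R^{-1}\rangle\le1.13^3\,\frac{B(\frac12-\alpha)B(3\alpha-\frac12)}{B(\alpha)^2}<2.1,
\qquad
\frac{\langle R^2\rangle}{\langle R\rangle^2}\le1.13^3\,\frac{B(\alpha)B(1-3\alpha)}{B(\frac12-\alpha)^2}<1.64.\qedhere
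\]
\end{proof}

\section{Variational Framework and Fourier Decomposition}\label{sec:framework}

\subsection{The Index Form}
Orient the hexagons by reflecting $N$. Then the normal of $h$ is
\[
n_h=\sum_i\varsigma_i(h)N_ie_i,\qquad\varsigma_i(h)=\sin(\pi h_i/2)\in\{\pm1\}.
\]
Orient the quadrilateral $y$ containing the edge $h+e_i$ by $n_{h+2e_i}-n_h=-\varsigma_i(h)e_i$. This choice depends only on the plane of $y$.

A \emph{normal variation} is a field $un$, where $u$ has finite Dirichlet energy $\E(u)$ on each face and satisfies the junction condition
\begin{equation}\label{eq:junction}
u_y=u_{h+2e_i}-u_h\quad\text{on the edge }h+e_i.
\end{equation}
The normal components $u=X\cdot n$ of smooth vector fields are examples. The variation is volume-preserving when
\begin{equation}\label{eq:volume}
\sum_{h\in\lambda+\{\pm1\}^3}\int u_h\,dA-\sum_{i=1}^3\left(\int u_{\lambda+2e_i}\,dA-\int u_{\lambda-2e_i}\,dA\right)=0\qquad(\lambda\in\Lambda).
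\end{equation}
Indeed, the left side is the first variation of volume for $\lambda\in4\Z^3$, and its negative for the other cells.

The index form is $Q(u)=\sum_hQ_H(u_h)+\sum_yQ_F(u_y)$, where
\[
Q_H(u)=\E(u)-\int_H|A|^2u^2\,dA-\frac12\int_{\partial H}u^2\,d\varphi,\qquad
Q_F(u)=\E(u)+\int_{\partial F}u^2\,d\varphi.
\]
For periodic variations the sums run over one period. All terms are finite, since $|A|$ and $R^{-1}$ are integrable to powers greater than two and one, respectively.

To identify $Q$ with the second variation, consider a deformation with smooth initial velocity $X$. Since $K$ is stationary, the second derivative of area is $\int_K\mathfrak e(X)\,dA$, where, in an orthonormal tangent frame $E_1,E_2$,
\[
\mathfrak e(X)=\sum_a(n\cdot D_{E_a}X)^2+(\operatorname{div}_KX)^2-\sum_{a,b}(E_a\cdot D_{E_b}X)(E_b\cdot D_{E_a}X).
\]
Suppose first that $X$ vanishes near the vertices. The triple-junction formula \cite{Wang} expresses this integral as the sum over the faces of
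\[
\int\bigl(|\nabla u|^2-|A|^2u^2\bigr)\,dA-\int(\mathbf k\cdot\nu)u^2\,ds,
\]
where $\mathbf k$ is the curvature vector of the edge. Here $\mathbf k\,ds=-\mu\,d\varphi$, so
\begin{equation}\label{eq:second}
\int_K\mathfrak e(X)\,dA=Q(X\cdot n).
\end{equation}
A logarithmic cutoff at the vertices extends \eqref{eq:second} to all smooth $X$ that are periodic or compactly supported.

For an edge $e$ of a face, write $\bar u_e=\delta^{-1}\int_eu\,d\varphi$. We will use the following inequality. If $w$ has mean zero on a convex domain of diameter $\ell$ in the plane or in an open hemisphere, then
\begin{equation}\label{eq:poincare}
\int w^2\le(\ell/\pi)^2\,\E(w).
\end{equation}
See \cite{PW} for the plane, and \cite{AC} for manifolds with nonnegative Ricci curvature and convex boundary. Corners are handled by exhaustion with smooth convex domains.

\subsection{The Hexagonal Faces}
In the metric pulled back by the Gauss map, $\E$ is unchanged and $|A|^2dA$ is twice the area element. A function on $H$ is called \emph{even} or \emph{odd} according to its parity under the deck transformation.

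\begin{lem}\label{lem:odd}
The form $Q_H$ is positive definite on odd functions. For such functions,
\[
Q_H(u)\ge\tfrac32\,\delta\sum_e\bar u_e^2.
\]
\end{lem}

\begin{proof}
\step1{Reduction to rays.}
Use polar coordinates $(r,\vartheta)$, $\vartheta\in\R/4\pi\Z$, on the double cover of $T$. Put $\rho=\tan(r/2)$, and let $\rho_0$ be the minimum of $\rho$ on $\partial T$. Wirtinger's inequality on the circles $\rho<\rho_0$ gives $\E(u)\ge\int I(\vartheta)\,d\vartheta$, where
\[
I(\vartheta)=\int_0^{\rho(\vartheta)}\left(u_\rho^2+\mathbf 1_{\{\rho<\rho_0\}}\frac{u^2}{4\rho^2}\right)\rho\,d\rho.
\]
Apply $|(u^2)_\rho|\le2\rho u_\rho^2+u^2/(2\rho)$ for $\rho<\rho_0$, and Cauchy--Schwarz for $\rho>\rho_0$. On almost every ray this gives
\[
u^2\le G(\vartheta)I(\vartheta),\qquad G=2+\log\bigl(\rho(\vartheta)/\rho_0\bigr)\le2.62.
\]
On the boundary, \eqref{eq:varpi} gives
\[
J:=\frac{d\varphi}{d\vartheta}=\frac{\sin^2r}{\varpi}=\frac8{\sqrt3}-4\varpi-\frac1{3\varpi},\qquad 2(1-\cos r)\le0.086\,J.
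\]
Put $g=JG$. This function increases with $|\varphi|$ and is less than $0.885$. The two negative terms of $Q_H$ have total weight at most $0.586\,J\,d\vartheta$ on a ray. Hence
\[
Q_H(u)\ge\int(1-0.586\,g)I\,d\vartheta\ge\int_{\partial H}\frac{u^2}k\,d\varphi,\qquad k=\frac g{1-0.586\,g}.
\]
This proves definiteness. By Cauchy--Schwarz on each edge, it remains to show that $\langle k\rangle\le\frac23$.

\step2{The average of $k$.}
We have $JG_\varpi=2/\varpi$, $J_\varpi\ge42$ and $J_{\varpi\varpi}\ge-1332$. Thus
\[
g_\varpi=J_\varpi G+2/\varpi>100,\qquad g_{\varpi\varpi}\ge J_{\varpi\varpi}G-2/\varpi^2>-4000.
\]
Since $\varpi_\varphi^2\le0.0036$ and $\varpi_{\varphi\varphi}\ge0.34$, the function $g$ is convex in $\varphi$. The same is then true of $k$. Its values, rounded upward, are
\[
\begin{array}{c|ccccccc}
12|\varphi|/\delta&0&1&2&3&4&5&6\\ \hline
k&0.242&0.266&0.339&0.479&0.717&1.117&1.839
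\end{array}
\]
The trapezoidal rule overestimates the integral of a convex function. It gives $\langle k\rangle<0.66$.
\end{proof}

\begin{lem}\label{lem:even}
Let $u$ be even, with $\bar u_e=0$ for every edge. Then
\[
Q_H(u)\ge\tfrac12\E(u),\qquad Q_H(u)\ge\frac1{11}\left(\int_Hu\,dA\right)^2.
\]
\end{lem}

\begin{proof}
\step1{Coercivity.}
Regard $u$ as a function on $T$. Let $c$ be its mean over $T$, and put $w=u-c$. Then
\[
\int_Tu^2=\int_Tw^2+|T|c^2,\qquad\int_{\partial T}u^2\,d\varphi=\int_{\partial T}w^2\,d\varphi-3\delta c^2.
\]
Since $2|T|<3\delta/2$, we have $Q_H(u)\ge Q_H(w)$. The divergence theorem for $w^2\sin r\,\partial_r$ and \eqref{eq:varpi} give
\[
0.0794\int_{\partial T}w^2\,d\varphi\le2\|w\|^2+2\sin(\delta/2)\,\|w\|\,\|\nabla w\|,
\]
with norms in $L^2(T)$. Taking $\ell=\delta$ in \eqref{eq:poincare} yields $Q_H(u)\ge0.59\,\E(u)$.

\step2{The volume term.}
Averaging over coordinate permutations is a $Q_H$-orthogonal projection. It preserves the hypotheses and $\int_Hu\,dA$. By Step 1, we may therefore assume that $u$ is invariant. Then \eqref{eq:poincare} applies on one sixth of $T$, which is convex and has diameter $\delta/2$. The estimates of Step 1 improve to
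\begin{equation}\label{eq:invariant}
\int_{\partial H}u^2\,d\varphi\le0.305\,\E(u),\qquad Q_H(u)\ge0.84\,\E(u).
\end{equation}
Let $Z$ be the tangential part of $x-O$ on $H$, and put $f=(Z\cdot\nu)R$. Minimality gives $\operatorname{div}Z=2$ and $\operatorname{div}(|x-O|^2Z)\ge4|Z|^2$. By Lemma \ref{lem:geometry},
\[
6\delta\langle f\rangle=2|H|,\qquad\int_H|Z|^2\,dA\le|H|,\qquad\langle f^2\rangle\le1.84\langle f\rangle^2.
\]
Since the edge averages of $u$ vanish,
\[
2\int_Hu\,dA=\int_{\partial H}u\,(f-\langle f\rangle)\,d\varphi-\int_HZ\cdot\nabla u\,dA.
\]
It follows that
\[
\left|\int_Hu\,dA\right|\le\left(|H|\sqrt{\frac{0.84\cdot0.305}{6\delta}}+\frac{\sqrt{|H|}}2\right)\E(u)^{1/2}\le3.03\,\E(u)^{1/2}.
\]
Now use \eqref{eq:invariant} and $3.03^2<11\cdot0.84$.
\end{proof}

For a general function $u$ on the hexagon $h$, write its averages over the edges $h\pm e_i$ as $p_i\pm d_i$. There is a unique $b\in\R^3$ such that the Jacobi field $b\cdot N$ has average $p_i$ on the edges of type $i$. It is determined by
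\begin{equation}\label{eq:p}
p_i=2\beta m-\varepsilon b_i,\qquad m:=\tfrac12(b_1+b_2+b_3).
\end{equation}
Define $\eta$ by $\int_Hu\,dA=(8-|F|)m+\eta$.

\begin{prop}\label{prop:H}
We have
\[
Q_H(u)\ge-8\delta\beta m^2+2\delta\varepsilon|b|^2+3\delta|d|^2+\tfrac1{11}\eta^2.
\]
Moreover, $Q_H$ is positive definite on the subspace $\{m=0\}$.
\end{prop}

\begin{proof}
In the spherical metric, $\Delta N_i=-2N_i$. The outward flux of $\nabla N_i$ is $-\frac34\,d\varphi$ on the edges of type $i$ and $\frac12N_i\,d\varphi$ on the others. Green's formula therefore gives
\begin{equation}\label{eq:green}
Q_H(N_i,v)=-\delta\sum_{e\text{ of type }i}\bar v_e.
\end{equation}
Write $u=b\cdot N+u^-+u^0$, where $u^-$ is odd and $u^0$ is even with zero edge averages. By parity and \eqref{eq:green}, the three summands are $Q_H$-orthogonal. Also
\[
Q_H(b\cdot N)=-2\delta\,b\cdot p=2\delta\varepsilon|b|^2-8\delta\beta m^2.
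\]
Lemma \ref{lem:geometry}(a) gives $\eta=\int_Hu^0\,dA$. Both claims now follow from Lemmas \ref{lem:odd} and \ref{lem:even}.
\end{proof}

\subsection{The Quadrilateral Faces}
For a function $u$ on $F$, let $\bar u$ be the mean of its four edge averages. Define $\zeta$ by $\int_Fu\,dA=|F|\bar u+\zeta$.

\begin{prop}\label{prop:F}
We have
\[
Q_F(u)\ge4\delta\bar u^2+\tfrac{10}3\,\delta\sum_e(\bar u_e-\bar u)^2+\tfrac16\zeta^2.
\]
\end{prop}

\begin{proof}
Since $\int_{\partial F}u^2\,d\varphi\ge\delta\sum_e\bar u_e^2$, it is enough to prove
\begin{equation}\label{eq:Fgoal}
\E(u)\ge\tfrac73\,\delta\sum_e(\bar u_e-\bar u)^2+\tfrac16\zeta^2.
\end{equation}
Use Cartesian coordinates $(x,y)$ on $F$ with axes through the midpoints of the edges. One edge $e$ is a graph $x=\ell(y)$, $|y|\le1/\sqrt2$, with $1/\sqrt2\le\ell<0.829$. On this edge,
\[
\bar u_e=\int u(\ell(y),y)\,k(y)\,dy,\qquad k=\frac1\delta\left|\frac{d\varphi}{dy}\right|.
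\]
The edge has length $\delta\langle R\rangle\ge\sqrt2$. Thus Lemma \ref{lem:geometry}(c) gives
\[
\int k^2\,dy\le\frac{2.1}{\sqrt2\cos(\delta/2)}<1.51.
\]

Split $u$ according to its parity in $x$ and $y$. Split the part that is even in both variables according to its parity under $x\leftrightarrow y$. Both sides of \eqref{eq:Fgoal} are additive over these five parts.

\step1{The non-invariant parts.}
Here $\bar u=\zeta=0$. If $u$ is odd in both variables, all edge averages vanish. If $u$ is odd in $x$ and even in $y$, only two opposite edges contribute, and we integrate $u_x$ from the line $x=0$ to these edges. The case with $x$ and $y$ exchanged is the same. If $u$ is odd across the diagonals, we integrate from the diagonals to each edge, parallel to the corresponding axis. In every case the regions used for different edges are disjoint. Hence
\[
\sum_e\bar u_e^2\le1.51\cdot0.829\,\E(u)\le\frac3{7\delta}\,\E(u).
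\]

\step2{The invariant part.}
Subtract from $u$ its mean over $F$ to obtain $w$. Then $\zeta=-|F|\bar w_e$, and
\[
w(\ell,y)=\frac1\ell\int_0^\ell(w+xw_x)\,dx.
\]
The diameter of $F$ is two. By \eqref{eq:poincare} and symmetry, the integrals of $w^2$ and $w_x^2$ over $F\cap\{x>0\}$ are at most $2\E(u)/\pi^2$ and $\E(u)/4$. Therefore
\[
|\bar w_e|\le\sqrt{1.51}\left(\frac{2^{3/4}}\pi+\frac12\sqrt{\frac{0.829}3}\right)\E(u)^{1/2}\le\E(u)^{1/2}.
\]
Since $|F|^2<6$, this proves \eqref{eq:Fgoal}.
\end{proof}

\subsection{Fourier Decomposition}\label{subsec:fourier}
Let $u$ be periodic under $4n_0\Z^3$, where $n_0$ is a positive integer. The hexagon data $m,b_i,d_i,\eta$ are functions on $(2\Z+1)^3$. We expand them in the characters $e^{\ii\theta\cdot h}$, with $\theta\in\frac\pi{2n_0}\Z^3$ taken modulo $\pi\Z^3$.

Four of these characters have the same restriction to $\Lambda$. We group them into a class with representatives
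\[
\theta^0=\theta,\quad\theta^1=\theta+\tfrac\pi2(0,1,1),\quad
\theta^2=\theta+\tfrac\pi2(1,0,1),\quad\theta^3=\theta+\tfrac\pi2(1,1,0).
\]
Within a class, denote the Fourier coefficients of $m,b_i,d_i,\eta$ at $\theta^j$ by $m^j,b_i^j,-\ii d_i^j,\eta^j$. From now on $m,b_i,d_i,\eta$ also denote the resulting vectors in $\mathbb C^4$. Products of such vectors are componentwise, and $v\cdot v'=\sum_jv^jv'^j$. For $\{i,k,l\}=\{1,2,3\}$, put
\[
s_i^j=\sin\theta_i^j,\qquad c_i^j=\cos\theta_i^j,\qquad
w_i^j=e^{2\ii(\theta_i^j-\theta_i)}c_k^jc_l^j,
\]
\[
S=s_1s_2s_3,\qquad C=c_1c_2c_3,\qquad\omega_i=\sin\theta_i\cos\theta_i.
\]
Each $w_i$ is a real unit vector, and
\begin{equation}\label{eq:omega}
\omega_iw_i=s_iC,\qquad(s_i^jc_i^j)^2=\omega_i^2.
\end{equation}
Finally, define
\begin{equation}\label{eq:z}
z_i=s_i(2\beta m-\varepsilon b_i)+c_id_i,\qquad t_i=w_i\cdot z_i,\qquad z_i^\perp=z_i-t_iw_i.
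\end{equation}

\begin{prop}\label{prop:fourier}
For each class there are $\zeta_1,\zeta_2,\zeta_3\in\mathbb C$ such that
\[
Q(u)\ge4\delta(2n_0)^3\sum_{\mathrm{classes}}\mathfrak b_\theta,
\]
where the junction form $\mathfrak b_\theta$ is
\[
\mathfrak b_\theta=-2\beta|m|^2+\frac{|\eta|^2}{44\delta}
+\sum_{i=1}^3\left(\frac\varepsilon2|b_i|^2+\frac34|d_i|^2+|t_i|^2+\frac{10}3|z_i^\perp|^2+\frac{|\zeta_i|^2}{24\delta}\right).
\]
If $u$ is volume-preserving, then in every class
\begin{equation}\label{eq:constraint}
C\cdot\bigl((8-|F|)m+\eta\bigr)+\sum_{i=1}^3\omega_i\bigl(|F|t_i+\zeta_i\bigr)=0.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:junction}, the average of $u_y$ over the edge $e=h+e_i$ is
\[
(p_i-d_i)(h+2e_i)-(p_i+d_i)(h).
\]
By \eqref{eq:p}, one class contributes $2\ii\sum_jz_i^je^{\ii\theta^j\cdot e}$ to this quantity. Averaging over $e=y\pm e_k\pm e_l$ shows that it contributes $2\ii t_ie^{\ii\theta\cdot y}$ to $\bar u_y$, for $y\in\Lambda+2e_i$. Write its contribution to $\zeta(y)$ as $2\ii\zeta_ie^{\ii\theta\cdot y}$.

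For each $i$, a period contains as many edges of type $i$ as hexagons, and one quarter as many quadrilaterals normal to $e_i$. Summing Propositions \ref{prop:H} and \ref{prop:F} and applying Parseval's identity gives the inequality. The contribution of one class to \eqref{eq:volume} is $8e^{\ii\theta\cdot\lambda}$ times the left side of \eqref{eq:constraint}. Distinct classes give distinct characters of $\Lambda$, so each contribution vanishes.
\end{proof}

\section{Morse Index and Nullity of the Kelvin Foam}\label{sec:index}

\subsection{The Junction Form}
Fix a class, and put
\[
\gamma=|C|^2=\tfrac12\Bigl(1+\prod_i\cos2\theta_i\Bigr),\qquad
q=\sum_i\omega_i^2,\qquad\sigma^j=\sum_i(s_i^j)^2-1.
\]
For $m\in\mathbb C^4$, set
\[
D=C\cdot m,\qquad v_i=s_im,\qquad\tau_i=w_i\cdot v_i,\qquad v_i^\perp=v_i-\tau_iw_i.
\]
One may think of $D$ as a discrete divergence of $m$, and of $(v_i^\perp)$ as a discrete curl.

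\begin{lem}\label{lem:algebra}
For every $m\in\mathbb C^4$,
\begin{align}
\textstyle\sum_j\sigma^j|m^j|^2&\ge2|Sm|^2-|D|^2,\label{eq:a1}\\
\textstyle\sum_i|v_i^\perp|^2&\ge2\gamma|m|^2-2|D|^2,\label{eq:a2}\\
q|m|^2&=\gamma|m|^2+4|Sm|^2-|\sigma m|^2,\label{eq:a3}\\
q&\le\tfrac32\min(\gamma,1-\gamma).\label{eq:a4}
\end{align}
\end{lem}

\begin{proof}
Fix $j$, and let $P_1,P_2,P_3$ be the elementary symmetric functions of the three numbers $(s_i^j)^2$. Then
\[
\sigma^j=P_1-1,\qquad(S^j)^2=P_3,\qquad(C^j)^2=1-P_1+P_2-P_3,
\]
\[
\gamma=1-P_1+2P_2-4P_3,\qquad q=P_1-P_1^2+2P_2.
\]
These formulas give \eqref{eq:a3}. They also give $\sigma^j=\gamma-2(C^j)^2+2(S^j)^2$. Hence \eqref{eq:a1} follows from
\[
2\sum_j|C^jm^j|^2\le\Bigl(\sum_j|C^jm^j|\Bigr)^2+|D|^2\le\gamma|m|^2+|D|^2.
\]

Consider the Hermitian form $\sum_i|v_i^\perp|^2=\sum_i(|v_i|^2-|\tau_i|^2)$ in $m$. Its $j$-th diagonal entry is
\[
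2P_2-3P_3=2\gamma-2(C^j)^2+3(S^j)^2.
\]
Its $(0,1)$ entry is
\[
-\omega_2\omega_3(\sin^2\theta_1+2\cos^2\theta_1)=-S^0S^1-2C^0C^1.
\]
The same computation gives $-S^jS^{j'}-2C^jC^{j'}$ for every $j\ne j'$. Thus
\[
\sum_i|v_i^\perp|^2=2\gamma|m|^2-2|D|^2+4|Sm|^2-|S\cdot m|^2.
\]
Cauchy--Schwarz in $\mathbb C^4$ now gives \eqref{eq:a2}. Finally, the arithmetic--geometric mean inequality gives
\[
4q=3-\sum_i\cos^22\theta_i\le3-3\Bigl|\prod_i\cos2\theta_i\Bigr|,
\]
which is \eqref{eq:a4}.
\end{proof}

\begin{prop}\label{prop:mode}
If \eqref{eq:constraint} holds, then $\mathfrak b_\theta\ge0.03\,\gamma|m|^2$. If $\gamma=0$, then $\mathfrak b_\theta\ge4\beta|Sm|^2$.
\end{prop}

\begin{proof}
\step1{Completing squares.}
Take the Hermitian product of \eqref{eq:z} with $2v_i$. This gives
\[
4\beta|v_i|^2=2\operatorname{Re}\bigl(t_i\bar\tau_i+z_i^\perp\cdot\overline{v_i^\perp}
+\varepsilon\,b_i\cdot\overline{s_iv_i}-d_i\cdot\overline{c_iv_i}\bigr).
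\]
By Young's inequality, the right side is at most
\[
|t_i|^2+|\tau_i|^2-|t_i-\tau_i|^2+\tfrac{10}3|z_i^\perp|^2+\tfrac3{10}|v_i^\perp|^2
+\tfrac\varepsilon2|b_i|^2+2\varepsilon|s_iv_i|^2+\tfrac34|d_i|^2+\tfrac43|c_iv_i|^2.
\]
Sum over $i$. Using $1+2\varepsilon=2\beta$ and $\sum_i|c_iv_i|^2=q|m|^2$, we obtain
\begin{equation}\label{eq:squares}
\mathfrak b_\theta\ge2\beta\sum_j\sigma^j|m^j|^2+\frac7{10}\sum_i|v_i^\perp|^2-\Bigl(\frac73-2\beta\Bigr)q|m|^2+\mathcal R,
\end{equation}
where
\[
\mathcal R=\frac{|\eta|^2}{44\delta}+\sum_i\left(|t_i-\tau_i|^2+\frac{|\zeta_i|^2}{24\delta}\right).
\]
If $\gamma=0$, then $q=D=0$, and the second claim follows from \eqref{eq:a1}.

In general, write $\frac73-2\beta=\beta+(\frac73-3\beta)$, where both summands are positive. Apply \eqref{eq:a3} to the first summand and $q\le\frac32\gamma$ to the second. Together with \eqref{eq:a1} and \eqref{eq:a2}, this gives
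\begin{equation}\label{eq:before}
\mathfrak b_\theta\ge\Bigl(\frac72\beta-\frac{21}{10}\Bigr)\gamma|m|^2-\Bigl(2\beta+\frac75\Bigr)|D|^2+\beta|\sigma m|^2+\mathcal R.
\end{equation}

\step2{The volume constraint.}
By \eqref{eq:omega}, $\sum_i\omega_i\tau_i=D+C\cdot(\sigma m)$. Hence \eqref{eq:constraint} becomes
\[
-8D=C\cdot\bigl(|F|\sigma m+\eta\bigr)+\sum_i\omega_i\bigl(|F|(t_i-\tau_i)+\zeta_i\bigr).
\]
Cauchy--Schwarz yields
\[
64|D|^2\le\left[\gamma\Bigl(\frac{|F|^2}\beta+44\delta\Bigr)+q\bigl(|F|^2+24\delta\bigr)\right]\bigl(\beta|\sigma m|^2+\mathcal R\bigr).
\]
Since $|F|^2<5.5$, the square bracket is at most $24\gamma+16q$. By \eqref{eq:a4}, this is at most $24$. Therefore
\[
\beta|\sigma m|^2+\mathcal R\ge\tfrac83|D|^2.
\]
Substitute this into \eqref{eq:before}. The first claim follows because $2\beta+\frac75<\frac83$ and $\frac72\beta-\frac{21}{10}>0.03$.
\end{proof}

\subsection{Periodic and Compactly Supported Variations}

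\begin{proof}[Proof of Theorem \ref{thm:main}(a) and (b)]
\step1{The index.}
The lattice $\Lambda'$ contains some $4n_0\Z^3$. Thus we may lift a volume-preserving variation of $K/\Lambda'$ to the setting of Subsection \ref{subsec:fourier}. Note that
\[
\sum_{\lambda\in\{\pm2\}^3}|1+e^{\ii\theta\cdot\lambda}|^2=32\gamma.
\]
Propositions \ref{prop:fourier} and \ref{prop:mode} therefore give
\begin{equation}\label{eq:coercive}
Q(u)\ge10^{-3}\sum_h\sum_{\lambda\in\{\pm2\}^3}\bigl(m(h)+m(h+\lambda)\bigr)^2\ge0.
\end{equation}

\step2{The nullity.}
Let $a\in\R^3$. The translation field $a\cdot n$ is volume-preserving and has $m(h)=\frac12\sum_i\varsigma_i(h)a_i$. It is $Q$-orthogonal to every periodic variation $v$. Indeed, by \eqref{eq:green} and \eqref{eq:junction}, the two hexagons at the edge $h+e_i$ contribute $\varsigma_i(h)a_i\int v_y\,d\varphi$, and the quadrilateral contributes the opposite amount. These fields form a three-dimensional space.

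Conversely, suppose that $u$ is volume-preserving and $Q(u)=0$. By Proposition \ref{prop:mode}, the Fourier coefficients of $m$ vanish in every class with $\gamma>0$. There is exactly one class with $\gamma=0$. Its frequencies are $\frac\pi2e_1$, $\frac\pi2e_2$, $\frac\pi2e_3$ and $\frac\pi2(1,1,1)$. The second claim of the proposition excludes the last one. Thus $m$ is a linear combination of $\varsigma_1,\varsigma_2,\varsigma_3$.

After subtracting a translation, we have $m\equiv0$ and still $Q(u)=0$. Every face now contributes a positive definite form, by Proposition \ref{prop:H} and the definition of $Q_F$. Hence $u=0$. This proves (a).

\step3{Compact support.}
Extend a compactly supported volume-preserving variation periodically, with a period so large that the extension vanishes on the boundary of some cell. A translation field with this property is zero. Thus (a) implies (b).
\end{proof}

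\begin{rem}[The role of the constraint]
The function equal to one on the hexagons and zero on the quadrilaterals satisfies \eqref{eq:junction} and has $Q<0$. It inflates the cells centered on $4\Z^3$ at the expense of the others. Hence the volume constraint cannot be dropped.
\end{rem}

\subsection{Shears of the Period Lattice}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
\step1{The quadratic form.}
The initial velocity is $X=Mx+X_0$, where $X_0$ is periodic and $X\cdot n$ satisfies \eqref{eq:volume}. Since $\det L_t=1$, we have $\operatorname{tr}M=0$ and $\operatorname{tr}\ddot L_0=\operatorname{tr}M^2$. By stationarity and cubic symmetry, the second derivative of the area per cell is
\[
W(X)=\overline{\mathfrak e}(X)+\tfrac23A_0\operatorname{tr}M^2.
\]
Here $A_0$ is the area of $K$ per cell, and $\overline{\mathfrak e}(X)$ is the integral of $\mathfrak e(X)$ per cell. We regard $W$ as a quadratic form on all smooth fields $X$ of this kind. It is invariant under the symmetries of $K$. It is also unchanged when a Killing field is added to $X$, as one sees by composing $e^{tM}x+tX_0$ with rigid motions.

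We may thus assume that $M$ is symmetric. If $M=0$, the claim follows from (a) and \eqref{eq:second}. It remains to prove that $W(X)>0$ when $M\ne0$.

\step2{Reduction to simple shears.}
Averaging $X_0$ over $\Lambda$ splits off a $W$-orthogonal periodic summand, on which $W\ge0$. Hence we may assume that $X_0$ is $\Lambda$-periodic. Now decompose under the symmetry group of the cube, whose real irreducible representations are absolutely irreducible. The traceless symmetric matrices split into two inequivalent irreducible summands. They contain $a\otimes k+k\otimes a$ for
\[
(a,k)=(e_1,e_2)\qquad\text{and}\qquad(a,k)=(e_1-e_2,\,e_1+e_2),
\]
respectively. On the other isotypic components $M=0$. By Schur's lemma, it is enough to test $W$ on the images of these two matrices under equivariant linear maps. Such an image is odd under reflection in $a^\perp$, and its linear part is a multiple of the given matrix. If the multiple is zero, then $W\ge0$ by (a). Otherwise, after scaling and adding a rotation, we have
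\[
X=(k\cdot x)a+X_0,\qquad W(X)=\overline{\mathfrak e}(X),
\]
with $X$ still odd under that reflection.

\step3{Lamination.}
Let $L$ be a large multiple of four. Let $\psi$ be the distance to $2L\Z$, smoothed in a fixed way near its corners, and put
\[
X_L=\psi(k\cdot x)\,a+\psi'(k\cdot x)X_0.
\]
This field is periodic. Outside layers of bounded width it equals $\pm X$ plus a constant, and so preserves cell volumes. Within each layer, the volume errors are periodic along the layer and odd under reflection in $a^\perp$. They therefore sum to zero over a period of the layer. We remove them by a correction, independent of $L$, that transfers volume between neighboring cells near the layer. The corrected field satisfies
\[
\overline{\mathfrak e}(X_L)=W(X)+O(1/L).
\]

Translation by $\lambda\in\{\pm2\}^3$ reverses the orientation of the hexagons. Hence, outside the layers, the data of $X_L\cdot n$ satisfy
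\[
|m(h)+m(h+\lambda)|=\tfrac12|k\cdot\lambda|\,\Bigl|\sum_i\varsigma_i(h)a_i\Bigr|.
\]
The right side is at least one for a fixed positive proportion of the pairs $(h,\lambda)$. By \eqref{eq:second} and \eqref{eq:coercive}, $\overline{\mathfrak e}(X_L)$ has a positive lower bound for all large $L$. Letting $L\to\infty$ gives $W(X)>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} B. Andrews and J. Clutterbuck, \emph{Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue}, Anal. PDE \textbf{6} (2013), 1013--1024.
\bibitem{KR} A. M. Kraynik and D. A. Reinelt, \emph{Linear elastic behavior of dry soap foams}, J. Colloid Interface Sci. \textbf{181} (1996), 511--520.
\bibitem{KS} R. Kusner and J. M. Sullivan, \emph{Comparing the Weaire--Phelan equal-volume foam to Kelvin's foam}, Forma \textbf{11} (1996), 233--242.
\bibitem{Mat} E. Matinpour, \emph{Morse index and nullity of rotationally symmetric $Y$-singular minimal surfaces}, arXiv:2410.15534.
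\bibitem{MX} E. Milman and B. Xu, \emph{Standard bubbles (and other M\"obius-flat partitions) on model spaces are stable}, arXiv:2504.11185.
\bibitem{Nehari} Z. Nehari, \emph{Conformal Mapping}, McGraw-Hill, New York, 1952.
\bibitem{PW} L. E. Payne and H. F. Weinberger, \emph{An optimal Poincar\'e inequality for convex domains}, Arch. Rational Mech. Anal. \textbf{5} (1960), 286--292.
\bibitem{Ross} M. Ross, \emph{Schwarz' $P$ and $D$ surfaces are stable}, Differential Geom. Appl. \textbf{2} (1992), 179--195.
\bibitem{Kelvin} W. Thomson (Lord Kelvin), \emph{On the division of space with minimum partitional area}, Philos. Mag. (5) \textbf{24} (1887), 503--514.
\bibitem{Tran} H. Tran, \emph{Index characterization for free boundary minimal surfaces}, Comm. Anal. Geom. \textbf{28} (2020), 189--222.
\bibitem{Wang} G. Wang, \emph{Curvature estimates for stable minimal surfaces with a common free boundary}, arXiv:2102.09720.
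\bibitem{WP} D. Weaire and R. Phelan, \emph{A counter-example to Kelvin's conjecture on minimal surfaces}, Philos. Mag. Lett. \textbf{69} (1994), 107--110.
\end{thebibliography}

\end{document}
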